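\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Syzygies, Local Cohomology\\ and Series of Doubly Pure Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a polynomial ring of characteristic zero, the Betti table and the local
cohomology table of a graded module decompose simultaneously, with one set of
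positive coefficients, into the tables of what we call \emph{doubly pure} modules.
This determines all linear inequalities between syzygies and cohomology.
\end{abstract}

\section*{Introduction}

Let $\KK$ be a field of characteristic $0$, let $S=\KK[x_1,\dots,x_n]$ with maximal
ideal $\mm$, and put $s(j)=\dim S_j$. All modules are graded and finitely generated.
The \emph{table} $T(M)$ of a module $M$ consists of the two arrays
$$
\beta_{i,j}=\dim\Tor_i(M,\KK)_j,\qquad
\gamma_{i,u}=\dim\Ext^i(M,S)_{-u}=\dim H^{n-i}_\mm(M)_{u-n},
$$
where $0\le i\le n$. It records the Betti table of $M$ and the local cohomology
of $M$, and so also the cohomology of every twist of the sheaf $\widetilde M$ on
$\PP^{n-1}$. The two arrays are linked by the equations
\begin{equation}\label{euler}
\sum_i(-1)^i\gamma_{i,u}=\sum_{i,j}(-1)^i\beta_{i,j}\,s(j-u).
\end{equation}

Boij--S\"oderberg theory has two halves, which treat syzygies and cohomology
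separately. Betti tables are positive combinations of the Betti tables of pure
resolutions, by Eisenbud--Fl\o ystad--Weyman \cite{EFW}, Eisenbud--Schreyer
\cite{ES1} and Boij--S\"oderberg \cite{BS}. Cohomology tables of coherent sheaves are
convergent series of supernatural tables, by Eisenbud--Schreyer \cite{ES1,ES2}.
The duality between the halves (see also Eisenbud--Erman \cite{EE}) pairs the
resolution of one object with the cohomology of another. It does not say which
syzygies and which cohomology can belong to the \emph{same} module. We answer that
question.

\begin{theorem}
The table of any graded $S$-module is a convergent series, with positive
coefficients, of tables of modules that have a pure resolution and, in each degree,
at most one nonzero local cohomology group.
\end{theorem}

The summands can be listed. A \emph{type} $(d;z)$ consists of integers
$0\le c\le p\le n$, a sequence of \emph{degrees} $d_0<\dots<d_p$, and a sequence of
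\emph{roots}
$$
-\infty=z_1=\dots=z_c<z_{c+1}<\dots<z_p\qquad\hbox{with}\quad z_i\le d_{i-1}.
$$
The degrees and the finite roots are integers. We put $z_0=-\infty$ and
$z_{p+1}=\infty$. A nonzero module is \emph{doubly pure} of type $(d;z)$ if its
projective dimension is at most $p$ and
$$
\beta_{i,j}=0\hbox{ unless }j=d_i,\qquad\quad
\gamma_{i,u}=0\hbox{ unless }z_i<u<z_{i+1}.
$$
The building blocks of both halves of the theory are special cases. When $c=p$ we get
the Cohen--Macaulay modules with pure resolutions. If $\mathcal E$ is a supernatural
bundle on $\PP^{n-1}$ and $d_0\gg0$, then $\bigoplus_{j\ge d_0}H^0(\mathcal E(j))$ is
doubly pure with $p=n-1$ and $d_i=d_0+i$, and the $z_i-n$ are the roots of its
Hilbert polynomial. In general the right side of (\ref{euler}) is a discrete spline
with knots $d_i$ and zeros $z_i$, and the inequalities $z_i\le d_{i-1}$ are analogues
of the Schoenberg--Whitney conditions for spline interpolation.

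Here is the precise result. Series converge entry by entry.

\begin{theorem}\label{main}
\begin{enumerate}
\item For each type there is a doubly pure module. Its Betti numbers
$\beta_{0,d_0},\dots,\beta_{p,d_p}$ are positive. Its table $T^{d;z}$ is determined by
the type up to a scalar, and spans an extremal ray of the cone generated by the tables
of modules.
\item For each module $M$ there are real numbers $q_{d;z}\ge0$ with
$$
T(M)=\sum q_{d;z}\,T^{d;z}.
$$
\item If $H^i_\mm(M)$ has finite length for all $i<\dim M$, then the sum may be taken
finite, with rational coefficients.
\end{enumerate}
\end{theorem}

Thus a linear inequality among finitely many of the $\beta_{i,j}$ and $\gamma_{i,u}$
holds for all modules if and only if it holds for the tables $T^{d;z}$. These are
found by linear algebra (Lemma \ref{line}); for $c=0$ their Betti numbers are the
maximal minors of the matrix $\big(s(d_a-z_b)\big)$. Corollary \ref{facets} gives the
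dual description, by explicit inequalities, for the modules whose sheaves are vector
bundles.

The closest earlier work is that of Fl\o ystad \cite{F}, who proposed studying the
Betti numbers of a complex together with its homology and that of its dual, and made
conjectures in the squarefree case, and that of De Stefani--Smirnov \cite{DS}, who
described the cone of the arrays $\gamma$ alone for modules of dimension at most two.

\begin{example}
Let $n=3$ and let $I$ be the ideal of a point in $\PP^2$. For $k\ge0$ the table $T_k$
of type $(1,2;\,1-k)$ can be normalized so that
$$
\beta_{0,1}=k+3,\qquad\beta_{1,2}=k+1,\qquad
\gamma_{1,u}=(3-u)(u+k-1)\quad\hbox{for }1-k<u\le2.
$$
Then
$$
T(I)=\sum_{k\ge0}\frac{2}{(k+1)(k+2)(k+3)}\,T_k .
$$
On cohomology this is the series of \cite[Example 0.3]{ES2}. The same series sums to
the two generators and the one syzygy of $I$.
\end{example}

The two separate theories, even combined with (\ref{euler}), do not imply Theorem
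\ref{main}.

\begin{example}
Let $n=3$, and let $M$ be the cokernel of a general map $S(-2)^2\to S^8$. Let $M'$ be
the module of twisted global sections of a direct sum of three supernatural bundles
$\mathcal E$ of rank $2$, with $\chi(\mathcal E(u-3))$ equal to $(u+2)(u-2)$, $u(u-3)$
and $u(u-2)$. The modules $M$ and $M'$ have the same Hilbert function and depth, and
$\beta(M)$ and $\gamma(M')$ satisfy (\ref{euler}). The nonzero numbers
$\gamma_{1,u}(M')$ are
$$
\begin{array}{c|cccc}
u&-1&0&1&2\\ \hline
\gamma_{1,u}&3&4&6&2
\end{array}
$$
Yet no positive multiple of $(\beta(M),\gamma(M'))$ is the table of a module. The only
summand that could contribute to $\gamma_{1,-1}$ has type $(0,2;-2)$, and its values
in these four positions are proportional to $5,7,6,2$. So we would need
$5\gamma_{1,0}\ge7\gamma_{1,-1}$, that is, $20\ge21$.
\end{example}

\begin{proof}[Outline of the proof of Theorem \ref{main}]
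One family of pure complexes $Q$, with at most one homology group in each degree,
does two jobs. The duals of these complexes resolve the doubly pure modules
(\S\ref{pure}). The complexes also supply the inequalities: if $F$ resolves $M$, then
$\Hom(F,Q)_0$ has one filtration that sees $\gamma(M)$ and another that sees
$\beta(M)$, and we compare the two (\S\ref{positivity}).

In \S\ref{step} the inequalities show that a doubly pure table can always be
subtracted along the edge of a table whose intermediate cohomology is finite. The
device of remembering only the interior entries of the original table is taken from
\cite{ES2}. In \S\ref{proof} we approximate an arbitrary module by modules of this
kind and pass to the limit. The complexes $Q$ are constructed in \S\ref{construction}
from Kostant's theorem. The construction is a relative of Zelevinsky's functor
\cite{Z}, which Sam and VandeBogert \cite{SV} used to produce pure resolutions.
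\end{proof}

The characteristic is used only in \S\ref{construction}, and we do not know whether
the theorem holds in positive characteristic. The decomposition is not unique in
general. Like the rest of the theory, it describes tables only up to multiples.

\section{Doubly Pure Modules}\label{pure}

The following theorem is proved in \S\ref{construction}.

\begin{theorem}[Existence]\label{existence}
Let $u_0<\dots<u_m$ and $y_1<\dots<y_r$ be integers with $0\le r\le m$ and
$u_k\le y_k$ for $1\le k\le r$. Put $c=m-r$, $y_0=-\infty$ and $y_{r+1}=\infty$.
Suppose either that $m\le n$, or that $r=m=n+1$ and $y_1\le u_m-n$. There is a graded
complex
$$
Q:\quad S(-u_0)^{b_0}\longleftarrow S(-u_1)^{b_1}\longleftarrow\cdots
\longleftarrow S(-u_m)^{b_m},
$$
with $b_k>0$ for $k\le\min(m,n)$, such that:
\begin{enumerate}
\item $H_k(Q)_j=0$ unless $k\le r$ and $y_k<j<y_{k+1}$, and $\dim H_r(Q)\le n-c$.
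\item If $m<n$, $k\le r$, $y_k<j<y_{k+1}$ and $j\ge u_k$, then $H_k(Q)_j\ne0$.
\end{enumerate}
\end{theorem}

We use a standard form of the acyclicity lemma.

\begin{lemma}\label{acyclic}
A finite free complex $F=(F_0\leftarrow F_1\leftarrow\cdots)$ is a resolution if and
only if $\codim H^i(F^*)\ge i$ for all $i$.
\end{lemma}

\begin{proof}
The condition is necessary because a regular local ring of dimension $h$ has global
dimension $h$. Conversely, suppose that it holds, and localize at a prime of height
$h$ that is minimal in the support of $\bigoplus_{i>0}H_i(F)$. There $F^*$ is exact in
degrees $>h$, so $F$ is homotopy equivalent to a free complex of length $\le h$ whose
higher homology has finite length. By the Peskine--Szpiro acyclicity lemma this
homology is zero, a contradiction.
\end{proof}

Given a type $(d;z)$, apply Theorem \ref{existence} with
\begin{equation}\label{dualdata}
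m=p,\qquad r=p-c,\qquad u_k=-d_{p-k},\qquad y_k=-z_{p+1-k},
\end{equation}
and let $F_i=Q_{p-i}^*$. The module $H^i(F^*)=H_{p-i}(Q)$ is zero for $i<c$, has
codimension $\ge c$ for $i=c$, and has finite length for $i>c$. By Lemma
\ref{acyclic}, $F$ is a resolution. It resolves a doubly pure module of type $(d;z)$
whose $p+1$ Betti numbers are positive.

\begin{lemma}\label{line}
Let $(d;z)$ be a type. Consider the vectors $(a_0,\dots,a_p)\in\mathbb R^{p+1}$ for
which
$$
\chi(u)=\sum_i(-1)^ia_i\,s(d_i-u)
$$
vanishes at $z_{c+1},\dots,z_p$ and is $O(|u|^{n-1-c})$ as $u\to-\infty$. They form a
line, spanned by the Betti numbers of the module just constructed.
\end{lemma}

\begin{proof}
These Betti numbers have the required properties by (\ref{euler}). The growth
condition is equivalent to the $c$ equations $\sum(-1)^ia_id_i^e=0$ for $0\le e<c$,
which are independent by Vandermonde's formula. List them first, followed by
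$\chi(z_p)=0,\dots,\chi(z_{c+1})=0$. We must show that these $p$ equations are
independent.

Let $c\le e<p$. With $u_k$ and $y_k$ as in (\ref{dualdata}), apply Theorem
\ref{existence} to $u_0,\dots,u_e$ and $y_1,\dots,y_{e-c}$. Put $a_{p-k}=b_k$ for
$k\le e$, and let the other $a_i$ be zero. By part 1 this vector satisfies the first
$e$ equations. By part 2, with $k=e-c$ and $j=y_{e-c+1}$, it does not satisfy the
next one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
Existence has been shown. Suppose that a table satisfies (\ref{euler}), vanishes
wherever the definition of a doubly pure module of type $(d;z)$ requires, and has
$\gamma_{c,u}=O(|u|^{n-1-c})$. Lemma \ref{line} determines its array $\beta$ up to a
scalar, and then (\ref{euler}) determines $\gamma$. By Lemma \ref{acyclic} this
applies to the table of every doubly pure module of that type. It also applies to any
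non-negative summand of that table satisfying (\ref{euler}), which proves
extremality.
\end{proof}

\section{Positive Functionals on Tables}\label{positivity}

We need a version of the complexes $Q$ without the hypothesis $u_k\le y_k$. Let
$u_0<\dots<u_m$ and $y_1<\dots<y_m$ be integers, with $m\le n$, or with $m=n+1$ and
$y_1\le u_m-n$. Let $\ell$ be the largest index with $y_\ell<u_\ell$, where
$y_0=-\infty$. Apply Theorem \ref{existence} to $u_\ell,\dots,u_m$ and
$y_{\ell+1},\dots,y_m$, and place the result in homological degrees $\ell,\dots,m$. We
call it the \emph{test complex} $Q(u;y)$. Write $b_k$ for the rank of its $k$-th term
and $h_k(j)$ for the dimension of its $k$-th homology in degree $j$. Then:
\begin{enumerate}
\item[(a)] $b_k>0$ for $\ell\le k\le\min(m,n)$.
\item[(b)] $h_k(j)=0$ unless $y_k<j<y_{k+1}$ and $j\ge u_\ell$.
\item[(c)] If $m<n$, $k\ge\ell$, $y_k<j<y_{k+1}$ and $j\ge u_k$, then $h_k(j)>0$.
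\end{enumerate}
The construction in \S\ref{construction} exhibits the nonzero $b_k$ and $h_k(j)$ as
dimensions of skew Schur modules of $\KK^n$.

A test complex defines linear functionals on tables by
$$
A_k^t=b_k\sum_{a-k\le t}(-1)^{t-a+k}\gamma_{a,u_k},\qquad
B_j^t=\sum_kh_k(j)\sum_{a-k\le t}(-1)^{t-a+k}\beta_{a,j},
$$
where the inner sums run over $a$. Since
$\sum_k(-1)^kb_k\,s(j-u_k)=\sum_k(-1)^kh_k(j)$, every table satisfying (\ref{euler})
also satisfies
\begin{equation}\label{balance}
\sum_{a,k}(-1)^{a-k}b_k\gamma_{a,u_k}-\sum_{a,j,k}(-1)^{a-k}h_k(j)\beta_{a,j}=0.
\end{equation}
The inequalities we need are truncations of this identity.

\begin{theorem}[Positivity]\label{positive}
For every test complex, every $0\le\kappa\le m$ and all integers $t,\delta$, the table
of any module satisfies
\begin{align}
A_\kappa^t&\le\sum_{k<\kappa}A_k^{t+1}+\sum_{k>\kappa}A_k^{t-1}+\sum_jB_j^t,
\label{ineqA}\\
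B_\delta^t&\le\sum_{j>\delta}B_j^{t+1}+\sum_{j<\delta}B_j^{t-1}+\sum_kA_k^t.
\label{ineqB}
\end{align}
\end{theorem}

\begin{proof}
For a finite complex $X$ of finite-dimensional vector spaces put
$$
e_t(X)=\sum_{v\le t}(-1)^{t-v}\dim H^v(X).
$$
For an exact triangle $X\to Y\to Z\to X[1]$, the number $e_t(X)+e_t(Z)-e_t(Y)$ is the
rank of $H^t(Z)\to H^{t+1}(X)$. Thus $e_t$ is subadditive. Given complexes
$C'\subseteq C''\subseteq C$, apply this to the triangles
$C''\to C''/C'\to C'[1]$ and $(C/C'')[-1]\to C''\to C$. We get
\begin{equation}\label{three}
e_t(C''/C')\le e_{t+1}(C')+e_{t-1}(C/C'')+e_t(C).
\end{equation}

Let $F$ be the minimal free resolution of the module, let $Q$ be the test complex, and
let $C=\Hom(F,Q)_0$, with $\Hom(F_a,Q_k)_0$ in cohomological degree $a-k$. The
subcomplexes $\Hom(F,Q_{\le k})_0$ form an increasing filtration of $C$, and the value
of $e_t$ on the $k$-th graded piece is $A_k^t$. The maps that vanish on all generators
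of $F$ of degree $<j$ form a decreasing filtration. Because $F$ is minimal, only the
differential of $Q$ survives in the $j$-th graded piece, so the value of $e_t$ on that
piece is $B_j^t$.

To prove (\ref{ineqA}), take for $C'\subseteq C''$ the steps $\kappa-1$ and $\kappa$
of the first filtration. In (\ref{three}), bound $e_{t+1}(C')$ and $e_{t-1}(C/C'')$ by
subadditivity along the first filtration, and $e_t(C)$ by subadditivity along the
second. Exchanging the roles of the two filtrations gives (\ref{ineqB}).
\end{proof}

\section{Removing One Summand}\label{step}

From now on a \emph{table} is any pair of real arrays $(\beta_{i,j})$,
$(\gamma_{i,u})$, indexed by $0\le i\le n$, with $\beta$ finitely supported. Its
\emph{essential entries} are the $\beta_{i,j}$, and the $\gamma_{i,u}$ with $i\ge1$.
We call a table \emph{finite} if it satisfies (\ref{euler}) and its essential entries
are non-negative and almost all zero. A finite table is determined by its essential
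entries. The table of a module is finite exactly when the associated sheaf is a vector
bundle, possibly zero.

A \emph{frame} of length $p\le n$ consists of integers $d_0<\dots<d_p$ and
$z_1<\dots<z_p$ with $z_i\le d_i$. This is weaker than the inequality required of a
type. As before $z_0=-\infty$ and $z_{p+1}=\infty$; we also put $d_{-1}=-\infty$ and
$d_{p+1}=\infty$. A frame divides the positions in a table into three classes. Those
with $i>p$ are \emph{outer}, and for $i\le p$ the classes are
$$
\begin{array}{c|ccc}
&\hbox{\emph{outer}}&\hbox{\emph{edge}}&\hbox{\emph{inner}}\\ \hline
\beta_{i,j}&j<d_i&j=d_i&j>d_i\\
\gamma_{i,u}&u\le z_i&z_i<u<z_{i+1}&u\ge z_{i+1}
\end{array}
$$
A finite table is \emph{admissible} for the frame if it vanishes at the outer
positions, and agrees at the inner positions with some table that satisfies all the
inequalities of Theorem \ref{positive}.

The following changes of frame only shrink the set of inner positions. They therefore
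preserve admissibility, provided that the result is again a frame:
\begin{itemize}
\item raising $d_i$ by one, if $\beta_{i,d_i}=0$;
\item raising $z_i$ by one, if $\gamma_{i,z_i+1}=0$;
\item deleting $d_p$ and $z_p$, if $p\ge1$ and all $\beta_{p,j}$ and $\gamma_{p,u}$
vanish.
\end{itemize}

\begin{lemma}\label{edge}
Let $T$ be admissible for a frame of length $p$, and let $1\le i\le p$.
\begin{enumerate}
\item Suppose that $\beta_{i,d_i}>0$. Then $z_i<d_i$. If moreover $d_{i-1}=d_i-1$,
then $\beta_{i-1,d_{i-1}}>0$.
\item Suppose that $\gamma_{i,z_i+1}>0$, that $z_i+1<v<z_{i+1}$ and that $v\le d_i$.
If $p=n$, suppose also that $\max(v,z_n)\ge d_0+n$. Then $\gamma_{i,v}>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we choose a test complex, and let $\Lambda$ be the sum of the terms of
(\ref{balance}) at inner positions. We shall identify $\Lambda\ge0$ with one of the
inequalities of Theorem \ref{positive}. Admissibility then gives $\Lambda(T)\ge0$.
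Note that the position of $\gamma_{a,z_e}$ is inner for $a<e$ and outer for $a\ge e$.

1. Assume that $d_{i-1}=d_i-1$ or that $z_i=d_i$. Take $m=p-1$ and
$$
(u_0,\dots,u_m)=(z_1,\dots,z_p),\qquad
(y_1,\dots,y_m)=(d_0,\dots,d_{i-2},d_{i+1},\dots,d_p).
$$
For $k\ge i$ we have $y_k=d_{k+1}\ge z_{k+1}=u_k$, so $\ell\le i-1$. Since
$d_i\ge u_{i-1}$, property (c) gives $h_{i-1}(d_i)>0$. If $z_i=d_i$ then $\ell=i-1$
and $u_\ell=d_i$, so by (b) all $h_k(j)$ with $j<d_i$ vanish. In either case no degree
$j$ strictly between $d_{i-1}$ and $d_i$ contributes to (\ref{balance}).

The position of $\gamma_{a,u_k}$ is inner if and only if $a-k\le0$. If $h_k(j)\ne0$,
then (b) shows that the position of $\beta_{a,j}$ is inner if and only if
$$
a-k\le-1\ \hbox{ (for }j<d_i),\qquad a-k\le0\ \hbox{ (for }j=d_i),\qquad
a-k\le1\ \hbox{ (for }j>d_i).
$$
Thus $\Lambda\ge0$ is inequality (\ref{ineqB}) with $\delta=d_i$ and $t=0$. The only
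edge positions that can occur are those of $\beta_{i-1,d_{i-1}}$ and $\beta_{i,d_i}$,
both with $k=i-1$. So (\ref{balance}) reads
$$
h_{i-1}(d_{i-1})\,\beta_{i-1,d_{i-1}}=h_{i-1}(d_i)\,\beta_{i,d_i}+\Lambda(T)>0.
$$
Hence $\beta_{i-1,d_{i-1}}>0$. Also $h_{i-1}(d_{i-1})>0$, which rules out $z_i=d_i$.

2. Take $m=p+1$ and
$$
(u_0,\dots,u_m)=(z_1,\dots,z_i,\,z_i+1,\,v,\,z_{i+1},\dots,z_p),\qquad
(y_1,\dots,y_m)=(d_0,\dots,d_p).
$$
The extra hypothesis for $p=n$ says that $y_1\le u_m-n$, so the test complex is
defined. We have $y_{i+1}=d_i\ge v=u_{i+1}$, and $y_k=d_{k-1}\ge z_{k-1}=u_k$ for
$k>i+1$. So $\ell\le i$, and $b_i>0$ by (a).

If $h_k(j)\ne0$ then $d_{k-1}<j<d_k$, so the position of $\beta_{a,j}$ is inner for
$a-k\le-1$ and outer otherwise. The position of $\gamma_{a,u_k}$ is inner if and only
if
$$
a-k\le0\ \hbox{ (for }k<i),\qquad a-k\le-1\ \hbox{ (for }k=i),\qquad
a-k\le-2\ \hbox{ (for }k>i).
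$$
Thus $\Lambda\ge0$ is inequality (\ref{ineqA}) with $\kappa=i$ and $t=-1$. The edge
positions that occur have $a=i$ and $k=i$ or $i+1$. So (\ref{balance}) reads
$$
b_{i+1}\,\gamma_{i,v}=b_i\,\gamma_{i,z_i+1}+\Lambda(T)>0,
$$
and $\gamma_{i,v}>0$.
\end{proof}

\begin{proposition}\label{subtract}
Let $T\ne0$ be admissible for some frame. There are a doubly pure module $P$ and a
number $q>0$ such that $T-qT(P)$ is admissible for some frame and has fewer nonzero
essential entries than $T$. If $T$ is rational, so is $q$.
\end{proposition}

\begin{proof}
Choose a frame of least length $p$ for which $T$ is admissible. We claim that some
$\beta_{p,j}$ is nonzero. For $p=0$ this follows from (\ref{euler}). Suppose that
$p\ge1$ and that all $\beta_{p,j}$ vanish. By minimality some $\gamma_{p,u}$ is
nonzero. Raise $d_p$ until it exceeds both $d_0+n$ and every $u$ with
$\gamma_{p,u}\neq0$. Then raise $z_p$ until $\gamma_{p,z_p+1}>0$. Part 2 of Lemma
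\ref{edge} gives $\gamma_{p,d_p}>0$, a contradiction.

It follows that the entries of the frames of length $p$ for which $T$ is admissible
are bounded above. Choose such a frame with $\sum d_i+\sum z_i$ maximal. We show by
descending induction that $\beta_{i,d_i}>0$ for all $i$. If $d_i+1<d_{i+1}$, this holds
because $d_i$ could otherwise be raised. If $d_i+1=d_{i+1}$, it holds by part 1 of
Lemma \ref{edge}. The same part now gives $z_i<d_i$ for all $i\ge1$. So, by
maximality again,
\begin{equation}\label{corner}
\gamma_{i,z_i+1}>0\quad\hbox{whenever }i\ge1\hbox{ and }z_i+1<z_{i+1}.
\end{equation}

We next find a doubly pure module $P$ such that $T(P)$ is supported at edge positions
and $T$ is positive wherever $T(P)$ has a nonzero essential entry.

Suppose first that $p=n$ and $z_n<d_0+n$. Let $P$ have degrees $d_0,\dots,d_n$ and all
roots $-\infty$. Then $P$ has finite length, and $\gamma_{i,v}(P)\ne0$ implies that
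$i=n$ and $d_0+n\le v\le d_n$. These are edge positions, and $T$ is positive at them by
(\ref{corner}) and part 2 of Lemma \ref{edge}.

Otherwise, let $k\le p$ be maximal such that $z_i\le d_{i-1}$ for all $1\le i\le k$.
Let $P$ have type $(d_0,\dots,d_k;z_1,\dots,z_k)$. If $\gamma_{i,v}(P)\ne0$, then
$v\le d_i$, because $\Ext^i(P,S)$ is a subquotient of a sum of copies of $S(d_i)$.
Moreover $z_i<v<z_{i+1}$: for $i<k$ this is the definition, and for $i=k$ we use
$d_k<z_{k+1}$. So these are edge positions, and for $i\ge1$ the table $T$ is positive
at them, again by (\ref{corner}) and part 2 of Lemma \ref{edge}.

In both cases let $q$ be the largest number for which the essential entries of
$T-qT(P)$ are non-negative. Then $q>0$, and the subtraction makes at least one more
essential entry zero. It changes no inner or outer entry, so the result is admissible.
\end{proof}

\begin{corollary}\label{facets}
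For a rational finite table $T$ the following are equivalent.
\begin{enumerate}
\item Some positive multiple of $T$ is the table of a module.
\item $T$ satisfies the inequalities of Theorem \ref{positive}.
\item $T$ is a finite sum of tables of doubly pure modules with positive rational
coefficients.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{positive} shows that 1 implies 2, and direct sums show that 3 implies 1.
If 2 holds, then $T$ is admissible for any frame of length $n$ with sufficiently
negative entries. Applying Proposition \ref{subtract} finitely many times gives 3.
\end{proof}

\section{Proof of the Decomposition Theorem}\label{proof}

For an integer $L$, write $T^{>-L}$ for the table obtained from $T$ by replacing with
zero the entries $\beta_{i,j}$ and $\gamma_{i,u}$ with $j,u\le-L$.

\begin{lemma}\label{approx}
For every module $M$ and every $L$ there is a module $M_L$ whose table is finite and
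satisfies $T(M_L)^{>-L}=T(M)^{>-L}$.
\end{lemma}

\begin{proof}
Let $G=(G^0\to\dots\to G^n)$ be the dual of the minimal resolution of $M$. For
$i=n,n-1,\dots,1$ in turn, modify $G$ as follows. Choose $e\ge L$ larger than the
degrees of all the generators of $G$. Choose homogeneous cycles whose classes generate
$H^i(G)_{\ge e}$, and add to $G^{i-1}$ free generators mapping to them. This gives
$H^i(G)$ finite length and leaves the higher cohomology alone. The complex remains
minimal, and it is unchanged in internal degrees $<L$. By Lemma \ref{acyclic}, the dual
of the final complex is the minimal resolution of a module, which we take as $M_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts 2 and 3]
We may assume $M\ne0$. Let $\Omega$ be the set of non-negative tables whose array
$\beta$ has sum $1$ and is supported where $\beta(M)$ is, and which satisfy
$$
\gamma_{i,u}\le\sum_j\beta_{i,j}\,s(j-u).
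$$
With entrywise convergence, $\Omega$ is compact and metrizable. The displayed bound
holds for $T(P)^{>-L}$, for every module $P$ and every $L$.

Take $L$ so large that all degrees in $\beta(M)$ exceed $-L$. Decompose $T(M_L)$ by
Corollary \ref{facets}, truncate, discard the summands that become zero and rescale the
others. This writes $T(M)^{>-L}=\int\tau\,d\mu_L(\tau)$, where $\mu_L$ is a finitely
supported positive measure on $\Omega$ of mass $\sum\beta_{i,j}(M)$. Each point of its
support is a multiple of some $(T^{d;z})^{>-L}$. Along a sequence $L\to\infty$ these
measures converge weakly to a measure $\mu$, and
$$
T(M)=\int_\Omega\tau\,d\mu(\tau).
$$
There are countably many types. So for part 2 it suffices to show that $\mu$-almost
every $\tau$ is a multiple of some $T^{d;z}$.

By Lemma \ref{acyclic} we have $\gamma_{i,u}(M)=O(|u|^{n-1-i})$. Fatou's lemma shows
that almost every $\tau$ satisfies
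\begin{equation}\label{growth}
\liminf_{u\to-\infty}\ \gamma_{i,u}(\tau)/|u|^{n-1-i}<\infty\qquad\hbox{for all }i.
\end{equation}
Let $\tau$ be such a point in the support of $\mu$. It is a limit of points in the
supports of the $\mu_L$, with $L\to\infty$, so it satisfies (\ref{euler}). In the types
of these points, the last degree is one of the degrees in $\beta(M)$. Passing to a
subsequence, we may assume that $p$ is constant and that each $d_i$ and $z_i$ either is
a constant integer or has limit $-\infty$. Say that those with limit $-\infty$ are
$d_0,\dots,d_{a-1}$ and $z_1,\dots,z_c$. Then $a\le p$, and $a\le c$ because
$z_i\le d_{i-1}$. Use the same letters for the limits. The array $\beta(\tau)$ is
supported at the positions $(i,d_i)$ with $a\le i\le p$, and $\gamma_{i,u}(\tau)=0$
unless $i\le p$ and $z_i<u<z_{i+1}$.

The right side of (\ref{euler}) for $\tau$ therefore vanishes at $z_{c+1},\dots,z_p$.
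For $u\ll0$ it is a polynomial equal to $\pm\gamma_{c,u}(\tau)$, so by (\ref{growth})
it is $O(|u|^{n-1-c})$. Replace $d_0,\dots,d_{a-1}$ by any increasing integers less
than $d_a$. Since $a\le c$, the result is a type. By Lemma \ref{line} the nonzero vector
$(0,\dots,0,\beta_{a,d_a}(\tau),\dots,\beta_{p,d_p}(\tau))$ is proportional to a vector
with positive entries. Hence $a=0$, and $\tau$ is a multiple of $T^{d;z}$. This proves
part 2.

For part 3 put $c=\codim M$. Choose an integer $v$ smaller than all degrees in
$\beta(M)$ and all $u$ with $\gamma_{i,u}(M)\ne0$ for some $i\ne c$. Let $P$ be a doubly
pure module whose table occurs in the series with positive coefficient. There are
finitely many possibilities for its degrees. For $u\le v$ the right side of
(\ref{euler}) for $P$ is a polynomial $\chi(u)$ of degree $<n$, which up to sign and
shift is the Hilbert polynomial of $P$.

If $\chi=0$, then $P$ has finite length, and its degrees determine its table up to a
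scalar. If $\chi\ne0$ and $P$ has $c'$ infinite roots, then $\gamma_{c',u}(P)\ne0$ for
$u\ll0$, so $c'=c$. If $P$ has a finite root, then $\chi$ vanishes at every integer of
$[z_{c+1},v]$, so $z_{c+1}>v-n$. Thus only finitely many tables occur, up to scalars.
They are rational, as is $T(M)$, so the coefficients may be chosen rational.
\end{proof}

\section{Proof of the Existence Theorem}\label{construction}

Let $U$ be a vector space with ordered basis $e_m,\dots,e_1,e_0$. We use the general
linear groups of subspaces $X$ spanned by consecutive basis vectors. The irreducible
rational representations of such a group are labelled by strictly increasing sequences
of integers $(a_l)$, indexed by the basis vectors $e_l$ of $X$: the highest weight of
$L(a)$ has entry $a_l-l$ at $e_l$. Let $\xi_l\in\mathfrak{gl}(U)$, for $l\ge1$, be the
matrix unit sending $e_l$ to $e_0$. The $\xi_l$ commute with one another. If we grade
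representations by their weight at $e_0$, then each $\xi_l$ has degree $1$. We need
three standard facts.

\smallskip\noindent
\emph{Kostant's theorem} \cite{K}. Let $X=\langle e_r,\dots,e_0\rangle$. The Koszul
homology $H_k(\xi_1,\dots,\xi_r;L(a_0,\dots,a_r))$ is concentrated in degree $a_k$. As a
representation of $\GL\langle e_r,\dots,e_1\rangle$ it is
$L(a_0,\dots,\widehat{a_k},\dots,a_r)$.

\smallskip\noindent
\emph{Pieri's rule, iterated.} Let $W$ be a vector space. The representation $L(a)$ of
$\GL(X)$ occurs in $L(a')\otimes\Sym(W\otimes X)$ if and only if $a'\le a$ termwise and
the skew diagram between the two highest weights has no column longer than $\dim W$.
The multiplicity space is the corresponding skew Schur module of $W$. The condition on
columns is automatic when $\dim X\le\dim W$.

\smallskip\noindent
\emph{Restriction.} If we delete the basis vectors of $X$ with the largest indices, the
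restriction of $L(a)$ contains the representation labelled by the remaining initial
segment of $a$. This subrepresentation is generated by the highest weight vector.

\begin{proof}[Proof of Theorem \ref{existence}]
Put $U'=\langle e_r,\dots,e_0\rangle$ and $E=\langle e_r,\dots,e_1\rangle$, and let $W$
have dimension $n-c$. Identify $W\otimes e_0$ with the span of $x_1,\dots,x_{n-c}$, and
rename the other $c$ variables $t_{r+1},\dots,t_m$. Set
$$
R'=\Sym(W\otimes U'),\qquad R=R'[t_{r+1},\dots,t_m]=\Sym(W\otimes E)\otimes S,
$$
with $W\otimes E$ in degree $0$. For $l\le r$ the element $\xi_l$ acts on $R$ as an
$S$-linear derivation with image in $\mm R$. Let $N=L(u_0,\dots,u_m)$, a representation
of $\GL(U)$. On $N\otimes R$ we have commuting $S$-linear operators of degree $1$,
$$
D_l=\xi_l\otimes1+1\otimes\xi_l\quad(1\le l\le r),\qquad
D_l=\xi_l\otimes1+1\otimes t_l\quad(r<l\le m).
$$
Their Koszul complex
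$\mathcal K=\bigwedge\langle\xi_1,\dots,\xi_m\rangle\otimes N\otimes R$ is
$\GL(E)$-equivariant. Put
$$
Q'=\Hom_{\GL(E)}\big(L(y_1,\dots,y_r),\,\mathcal K\big).
$$
By Pieri's rule this is a complex of graded free $S$-modules of finite rank. Let $Q$ be
the minimal complex homotopy equivalent to it. The functor
$\Hom_{\GL(E)}(L(y),-)$ is exact, so it commutes with homology.

We first compute the terms of $Q$. Modulo $\mm$ each $D_l$ becomes $\xi_l\otimes1$, so
$$
Q_k\otimes_S\KK=\Hom_{\GL(E)}\big(L(y),\,H_k(\xi_1,\dots,\xi_m;N)\otimes
\Sym(W\otimes E)\big).
$$
By Kostant's theorem this space lies in degree $u_k$, so $Q$ has the stated shape. The
label of $H_k(\xi_1,\dots,\xi_m;N)$ is $u$ with $u_k$ omitted. For $1\le l\le r$ its
$l$-th term is at most $u_l\le y_l$. If $m\le n$, then $\dim E\le\dim W$, and restriction
and Pieri's rule give $b_k>0$. If $r=m=n+1$ and $k\le n$, then the skew diagram has a
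column of length $n+1$ only if $y_1-1>u_m-m$. We have excluded this, so again $b_k>0$.

Now we compute the homology. The Koszul complex of $D_{r+1},\dots,D_m$ is a resolution of
$N\otimes R'$, by the map that substitutes $-\xi_l\otimes1$ for $t_l$. This map commutes
with $D_1,\dots,D_r$, with $\GL(E)$ and with $x_1,\dots,x_{n-c}$. Therefore
$$
H_k(Q)=\Hom_{\GL(E)}\big(L(y),\,H_k(\xi_1,\dots,\xi_r;N\otimes R')\big),
$$
where $\GL(U')$ acts diagonally on $N\otimes R'$. This vanishes for $k>r$. It is finitely
generated over $\KK[x_1,\dots,x_{n-c}]$, so it has dimension at most $n-c$.

Decompose $N\otimes R'$ into irreducible representations of $\GL(U')$ and apply Kostant's
theorem to each of them. We find that $H_k(Q)_j=0$ unless $y_k<j<y_{k+1}$, and that in
this case its dimension is the multiplicity of
$$
L(y_1,\dots,y_k,\,j,\,y_{k+1},\dots,y_r)
$$
in $N\otimes R'$. This proves part 1. If $j\ge u_k$, the displayed label is termwise at
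least $(u_0,\dots,u_r)$. If also $m<n$, then $\dim U'\le\dim W$. Restriction and Pieri's
rule then show that the multiplicity is positive, which proves part 2.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M.~Boij and J.~S\"oderberg, Betti numbers of graded modules and the
multiplicity conjecture in the non-Cohen--Macaulay case, \emph{Algebra Number Theory} 6
(2012), 437--454.

\bibitem{DS} A.~De Stefani and I.~Smirnov, Decomposition of graded local cohomology
tables, arXiv:1810.01536.

\bibitem{EE} D.~Eisenbud and D.~Erman, Categorified duality in Boij--S\"oderberg theory
and invariants of free complexes, arXiv:1205.0449.

\bibitem{EFW} D.~Eisenbud, G.~Fl\o ystad and J.~Weyman, The existence of pure free
resolutions, arXiv:0709.1529.

\bibitem{ES1} D.~Eisenbud and F.-O.~Schreyer, Betti numbers of graded modules and
cohomology of vector bundles, \emph{J. Amer. Math. Soc.} 22 (2009), 859--888.

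\bibitem{ES2} D.~Eisenbud and F.-O.~Schreyer, Cohomology of coherent sheaves and series
of supernatural bundles, arXiv:0902.1594.

\bibitem{F} G.~Fl\o ystad, Triplets of pure free squarefree complexes, arXiv:1207.2071.

\bibitem{K} B.~Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem,
\emph{Ann. of Math.} 74 (1961), 329--387.

\bibitem{SV} S.~V~Sam and K.~VandeBogert, From total positivity to pure free
resolutions, arXiv:2408.10408.

\bibitem{Z} A.~V.~Zelevinsky, Resolvents, dual pairs, and character formulas,
\emph{Funct. Anal. Appl.} 21 (1987), 152--154.

\end{thebibliography}
\end{document}
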